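\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\B{{\mathbb B}}
\def\Cn{\C^n}
\def\Ok{{\mathcal O}}
\def\T{{\mathcal T}}
\def\U{{\mathcal U}}
\def\dbar{\bar\partial}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ini}{in}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\theoremstyle{remark}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Uniform approximation on singular varieties]{Uniform approximation on strictly pseudoconvex sets in singular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass{32E30, 32C15, 32T15}

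\keywords{Mergelyan approximation, singular varieties, strictly pseudoconvex domains, free resolutions}

\begin{abstract}
Henkin, Kerzman and Lieb proved that a holomorphic function on a strictly pseudoconvex domain which is continuous up to the boundary is a uniform limit of functions holomorphic across the boundary. We prove this on arbitrary reduced complex spaces, with no condition on the singularities or on how they meet the boundary, and we estimate the rate of approximation.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be holomorphic in the unit ball $\B\subseteq\Cn$ and continuous on $\overline\B$. The dilations $f(rz)$ tend uniformly to $f$ as $r\to1^-$, so $f$ is a uniform limit of polynomials. One may ask whether the same is true on $Z\cap\overline\B$, where $Z$ is an analytic subvariety of a neighbourhood of $\overline\B$. If $Z$ is smooth and transversal to the sphere, then $f$ can be extended to the ball by the methods of Henkin, \cite{He2}, and the answer is yes. If $Z$ is singular on the sphere, then in general $f$ can neither be dilated nor extended.

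On manifolds, questions of this kind are answered by a classical theorem of Henkin, \cite{He1}, Kerzman, \cite{Ker}, and Lieb, \cite{Lieb}. It says that a smoothly bounded strictly pseudoconvex domain $G$ has the \emph{Mergelyan property}, i.e., every function in $C(\overline G)\cap\Ok(G)$ is a uniform limit of functions holomorphic near $\overline G$. Boundaries of class $C^2$ were treated by Forn{\ae}ss, \cite{For}, and defining functions with critical points by Henkin and Leiterer, \cite{HL}. There are versions for bounded functions, see \cite{CR}, and for maps into complex manifolds, due to Drinovec Drnov\v{s}ek and Forstneri\v{c}, \cite{DF}. We refer to \cite{FFW} for a survey.

The proofs of these results rely on integral kernels, or on solving the $\dbar$-equation with uniform estimates. On singular varieties, H\"older and $L^p$ estimates for $\dbar$ have been obtained for curves and for various isolated singularities, see for example \cite{FG,Rup}. Andersson and Samuelsson, \cite{AS}, constructed integral formulas on any variety of pure dimension, but their kernels have poles along the singular set. As far as we know, the approximation problem has remained open when a singular set of positive dimension crosses the boundary, even for algebraic subvarieties of the ball. We solve it in general.

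\begin{thm}\label{thmmain}
Let $X$ be a reduced complex space, and let $\rho:X\to\R$ be a continuous function such that $K=\{\rho\le0\}$ is compact. Assume that $\rho$ is strictly plurisubharmonic of class $C^2$ near $\{\rho=0\}$. Then every continuous function on $K$ which is holomorphic in $\{\rho<0\}$ is a uniform limit on $K$ of functions holomorphic in a neighbourhood of $K$.
\end{thm}

In particular, $G=\{\rho<0\}$ has the Mergelyan property, since continuous functions on $\overline G$ extend to $K$. The space $X$ need not be normal, Stein or of pure dimension, and no transversality is assumed. We also obtain an error estimate, Theorem~\ref{thmrate}. It gives bounded pointwise approximation of bounded holomorphic functions, and a Jackson type theorem for polynomial approximation on $Z\cap\overline\B$, see Corollary~\ref{corjackson}. Maps into complex manifolds are treated in Corollary~\ref{cormaps}.

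\subsection{Rescalings of a cusp}\label{ssectcusp}

A function as in Theorem~\ref{thmmain} is holomorphic on small ellipsoids inside the domain, and almost constant on small ellipsoids near the boundary. We want to patch these local approximations together. This requires estimates on the variety which are uniform in the position, size and shape of the ellipsoid. The following special case shows what the difficulty is, and how we will deal with it.

If we magnify the cusp $\{y^2=x^3\}$ by a factor $\tau^{-2}$, we get the curve $V_\tau=\{y^2=\tau^2x^3\}$, which tends to a double line as $\tau\to0$. The function $w=y/\tau$ is bounded by $1$ on $V_\tau\cap\B$, but any holomorphic extension of it has $y$-derivative $1/\tau$ at the origin. Thus the usual free resolution of $\Ok_{V_\tau}$, which starts with the restriction map $\Ok\to\Ok_{V_\tau}$, gives no uniform estimates. We use instead the non-minimal resolution
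\begin{equation}\label{eqcusp}
0\to\Ok^2\xrightarrow{\varphi_1}\Ok^2\xrightarrow{\varphi_0}\Ok_{V_\tau}\to0,
\end{equation}
where
\begin{equation*}
\varphi_0=\begin{pmatrix}1&w\end{pmatrix}\quad\text{and}\quad
\varphi_1=\begin{pmatrix}y&-\tau x^3\\-\tau&y\end{pmatrix}.
\end{equation*}
If $f=a(x)+b(x)w$, and $\Tr$ denotes summation over the two points above $x$, then $2a=\Tr f$ and $2x^3b=\Tr(fw)$. Hence $a$ and $b$ are bounded near $0$ in terms of $\sup|f|$, uniformly in $\tau$. Moreover, $\varphi_1$ is still injective as a morphism of sheaves when $\tau=0$, and this implies that also division by $\varphi_1$ can be done with uniform bounds.

We will show that resolutions like \eqref{eqcusp} exist for all affine rescalings of any variety of pure dimension. Section~\ref{sectprel} contains the background that we need. In Section~\ref{sectapprox}, we derive the approximation theorem for subvarieties of domains in $\Cn$ from an estimate of the distance to the holomorphic functions. In Section~\ref{sectdist}, we prove this estimate by means of the uniform resolutions, and these are constructed in Section~\ref{sectres}. The proof of Theorem~\ref{thmmain} is completed in Section~\ref{sectspaces}. Finally, Section~\ref{sectnaive} contains two examples which show why the usual reductions are not available on singular varieties.

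\section{Preliminaries}\label{sectprel}

We write $\B(z,r)$ for Euclidean balls, $\|\cdot\|_U$ for the supremum norm on $U$, and $\Ok_n$ for the ring of convergent power series in $n$ variables. The letter $C$ denotes constants which may change from one occurrence to the next.

\subsection{Functions on analytic varieties}

A function on a reduced complex space is holomorphic, or strictly plurisubharmonic of class $C^2$, if it is the restriction of such a function in local embeddings. These notions do not depend on the embeddings. By a theorem of Grauert and Remmert, locally uniform limits of holomorphic functions are holomorphic, see \cite{GR}, Chapter~V. If $F$ is an arbitrary complex-valued function on a variety $V$, and $\psi$ is real-valued, we let
\begin{equation*}
\dist_\psi(F,V):=\inf_{h\in\Ok(V)}\sup_V|F-h|e^{-\psi},
\end{equation*}
which we take to be $0$ if $V$ is empty.

We use H\"ormander's theorem, \cite{Hor}, Theorem~4.4.2, in the following form. If $\psi$ is plurisubharmonic on a ball contained in $\B$, and $g$ is a $\dbar$-closed $(0,q)$-form there, $q\ge1$, then $\dbar u=g$ has a solution such that
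\begin{equation}\label{eqhor}
\int|u|^2e^{-\psi}\le4\int|g|^2e^{-\psi},
\end{equation}
provided that the right-hand side is finite.

We also use a regularized maximum $\widetilde\max(s_1,\dots,s_p)$, see \cite{Dem}, Lemma~I.5.18. It is smooth, convex, non-decreasing in each variable and at least $\max s_i$, and it commutes with adding the same number to all variables. A variable which is smaller than another one by at least $2$ can be omitted, and $\widetilde\max(s)=s$.

\subsection{The division theorem}

Fix a linear form $L$ on $\R^n$ with positive coefficients, and order the monomials $z^\alpha e_i$ of $\Ok_n^m$ lexicographically by $(L(\alpha),i,\alpha)$. Unless otherwise stated, $L(\alpha)=|\alpha|$. For $g\neq0$, let $\ini(g)$ be the smallest monomial occurring in $g$. The following is the division theorem of Grauert and Hironaka, see \cite{Gal} or \cite{BM}, Section~6.

\begin{thm}\label{thmdiv}
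Let $g_1,\dots,g_p\in\Ok_n^m$ be non-zero. Every $u\in\Ok_n^m$ can be written as $\sum a_jg_j+v$, where $a_j\in\Ok_n$, and no monomial of $v$ is divisible by any $\ini(g_j)$.
\end{thm}

\subsection{Privileged neighbourhoods}

We say that a pair $(g,c)$ of holomorphic matrices is \emph{exact} at a point $z$ if
\begin{equation*}
\Ok^q\xrightarrow{c}\Ok^p\xrightarrow{g}\Ok^m
\end{equation*}
is exact at $z$. For a compact set $\Delta$, let $A(\Delta)$ be the Banach algebra of continuous functions on $\Delta$ which are holomorphic in the interior. If $(g,c)$ is exact at $z$, then $z$ has arbitrarily small compact convex neighbourhoods $\Delta$ such that $A(\Delta)^q\to A(\Delta)^p\to A(\Delta)^m$ is exact and the second map has closed range. This is the theorem on privileged neighbourhoods of Cartan and Douady, \cite{Dou}, \S7, applied to the cokernel of $g$. We need that this situation is stable under perturbations.

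\begin{lma}\label{lmapriv}
Let $g$, $c$ and $\Delta$ be as above. There are $\epsilon,C>0$ with the following property. Assume that $g'$ and $c'$ have entries in $A(\Delta)$, that $g'c'=0$, and that $\|g'-g\|_\Delta$ and $\|c'-c\|_\Delta$ are at most $\epsilon$. Then for every $b\in A(\Delta)^p$, there is $a\in A(\Delta)^q$ such that
\begin{equation*}
\|b-c'a\|_\Delta\le C\|g'b\|_\Delta.
\end{equation*}
\end{lma}

\begin{proof}
By the open mapping theorem, there is $C_0$ such that for each $b$, we can find $a$ with $\|b-ca\|\le C_0\|gb\|$ and $\|a\|\le C_0\|b\|$. If $\epsilon=1/(4C_0)$, then
\begin{equation*}
\|b-c'a\|\le C_0\|g'b\|+\|b\|/2.
\end{equation*}
We replace $b$ by $b-c'a$, which does not change $g'b$, and repeat. After $k$ steps, the norm is at most $2C_0\|g'b\|+2^{-k}\|b\|$. If $g'b\neq0$, we get the estimate with $C=3C_0$ after finitely many steps. If $g'b=0$, the successive corrections form a convergent series, whose sum $a$ satisfies $c'a=b$.
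\end{proof}

\section{Approximation on embedded varieties}\label{sectapprox}

Let $Z$ be an analytic subvariety of an open set $\Omega\subseteq\Cn$, and let $\rho$ be a strictly plurisubharmonic $C^2$ function on $\Omega$ such that $D:=\{\rho<1\}$ is relatively compact in $\Omega$. We let $K:=Z\cap\{\rho\le0\}$. For a function $F$ on $D$, we define the non-isotropic modulus of continuity $\omega_F(\delta)$ as the supremum of $|F(z)-F(\zeta)|$ over all $z,\zeta\in D$ such that
\begin{equation}\label{eqmodulus}
\rho(\zeta)\ge-2\delta\quad\text{and}\quad|z-\zeta|^2+|\partial\rho(\zeta)(z-\zeta)|\le\delta.
\end{equation}

\begin{thm}\label{thmrate}
There is a constant $C$, depending only on $Z$ and $\rho$, such that the following holds. Let $F$ be a bounded function on $D$ whose restriction to $Z\cap\{\rho<0\}$ is holomorphic, and let $0<\delta\le1$. Then there is $f_\delta\in\Ok(Z\cap D)$ such that
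\begin{align}
|F-f_\delta|&\le C\omega_F(\delta)\frac{\delta}{\delta+|\rho|}&&\text{on }K,\label{eqinside}\\
|F-f_\delta|&\le C\omega_F(\delta)e^{C/\delta}&&\text{on }Z\cap\{\rho\le1/2\}.\label{eqoutside}
\end{align}
\end{thm}

A continuous function on $K$ has a continuous extension $F$ to $\overline D$, and then $\omega_F(\delta)\to0$ as $\delta\to0$. Thus \eqref{eqinside} proves Theorem~\ref{thmmain} in the present setting.

We will obtain Theorem~\ref{thmrate} from a result about more general domains and weights. Assume that for each point $\zeta$ of an open set $D$, we are given a Hermitian norm $|\cdot|_\zeta$ on $\Cn$, and let $B(\zeta,s):=\{z:|z-\zeta|_\zeta<s\}$. We require that
\begin{equation}\label{eqslow}
B(\zeta,1)\subseteq D,\quad\text{and}\quad\tfrac12|v|_\zeta\le|v|_z\le2|v|_\zeta\ \text{ for }z\in B(\zeta,1).
\end{equation}
We consider weights $\psi\in C^2(D)$ whose Levi form $\mathcal L\psi$ and real Hessian $d^2\psi$ satisfy
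\begin{equation}\label{eqweight}
\mathcal L\psi(z;v)\ge c_0|v|_z^2\quad\text{and}\quad|d^2\psi(z)(v,v)|\le|v|_z^2
\end{equation}
for some $c_0>0$.

\begin{thm}\label{thmdist}
Let $Z$ be an analytic subvariety of $\Omega$, let $Q\subseteq\Omega$ be compact, and let $c_0>0$. There are $N\ge1$ and $C$, depending only on $Z$, $Q$ and $c_0$, such that if $D\subseteq Q$, and \eqref{eqslow} and \eqref{eqweight} hold, then
\begin{equation*}
\dist_{N\psi}(F,Z\cap D)\le C\sup_{\zeta\in D}\dist_{N\psi}\bigl(F,Z\cap B(\zeta,1)\bigr)
\end{equation*}
for every function $F$ on $Z\cap D$.
\end{thm}

Both sides involve only values on $Z$, and not those of extensions to the ambient space. The proof of Theorem~\ref{thmdist} is postponed to the next section.

\begin{proof}[Proof of Theorem~\ref{thmrate}]
All constants in this proof are independent of $\delta$. Define $\chi$ on $(-\infty,1)$ by $\chi(0)=0$ and
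\begin{equation*}
\chi'(s)=\frac1\delta\Bigl(\frac\pi2+\arctan\frac s\delta\Bigr)+\frac1{1-s},
\end{equation*}
so that $\chi''(s)=(\delta^2+s^2)^{-1}+(1-s)^{-2}$. Let $\sigma:=(\chi'')^{-1/2}$. Since $|\chi'''|\le2(\chi'')^{3/2}$ and $\pi/2+\arctan x\ge(1+x^2)^{-1/2}$, we have
\begin{equation}\label{eqchi}
|\sigma'|\le1,\qquad\chi'\ge1/\sigma,\qquad0\le(\log\chi')'\le1/\sigma.
\end{equation}
In addition, $\sigma(s)\le\min(1-s,\delta+|s|)$. On $D=\{\rho<1\}$, we let $\psi:=\chi\circ\rho$ and
\begin{equation*}
|v|_\zeta^2:=\kappa^{-2}\bigl(\chi'(\rho(\zeta))|v|^2+\chi''(\rho(\zeta))|\partial\rho(\zeta)v|^2\bigr),
\end{equation*}
where $\kappa>0$ is a small constant.

We first verify \eqref{eqslow}. Let $s=\rho(\zeta)$ and $z=\zeta+v\in B(\zeta,1)$, so that
\begin{equation}\label{eqv}
|v|^2\le\kappa^2/\chi'(s)\quad\text{and}\quad|\partial\rho(\zeta)v|\le\kappa\sigma(s).
\end{equation}
As $\chi'\circ\rho$ has a positive lower bound on $D$, all the ellipsoids $B(\zeta,1)$ lie in a fixed compact subset of $\Omega$ if $\kappa$ is small. By Taylor's formula and \eqref{eqchi},
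\begin{equation}\label{eqrho}
|\rho(z)-s|\le C\kappa\sigma(s)\le\sigma(s)/4.
\end{equation}
Hence $z\in D$, and by \eqref{eqchi}, the quotients $\sigma(\rho(z))/\sigma(s)$ and $\chi'(\rho(z))/\chi'(s)$ are $1+O(\kappa)$. Moreover, for any vector $u$,
\begin{equation*}
|\partial\rho(z)u-\partial\rho(\zeta)u|/\sigma(s)\le C|v||u|\chi'(s)\le C\kappa\sqrt{\chi'(s)}\,|u|.
\end{equation*}
This gives \eqref{eqslow} for small $\kappa$. Since
\begin{equation*}
\mathcal L\psi=\chi'\mathcal L\rho+\chi''|\partial\rho|^2\quad\text{and}\quad d^2\psi=\chi'd^2\rho+\chi''(d\rho)^2,
\end{equation*}
also \eqref{eqweight} holds for small $\kappa$, with $c_0$ a constant times $\kappa^2$. We take $N$ from Theorem~\ref{thmdist}, with $Q=\overline D$.

Next, we claim that for all $\zeta\in D$,
\begin{equation}\label{eqlocdist}
\dist_{N\psi}\bigl(F,Z\cap B(\zeta,1)\bigr)\le C\omega_F(\delta).
\end{equation}
If $s<-\delta$, then $\rho<0$ on $B(\zeta,1)$ by \eqref{eqrho}, so the left-hand side vanishes. Assume that $s\ge-\delta$. Then \eqref{eqrho} gives that $\rho\ge|s|/2-2\delta$ on $B(\zeta,1)$. Since $\chi$ is convex and $1\le\delta\chi'(0)\le3$, we get that $\psi\ge|s|/(2\delta)-6$ there. Let $j=\lceil1+|s|/\delta\rceil$, and divide the segment from $\zeta$ to $z=\zeta+v\in B(\zeta,1)$ into $j$ equal parts. By \eqref{eqv}, $|v|^2\le2\kappa^2\delta$, and $|\partial\rho(\zeta')v|\le C\kappa j\delta$ at each point $\zeta'$ of the segment. Thus, for small $\kappa$, the endpoints of each part satisfy \eqref{eqmodulus}, and
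\begin{equation*}
|F(z)-F(\zeta)|\le j\omega_F(\delta)\le2e^{|s|/(2\delta)}\omega_F(\delta)\le2e^{N(\psi(z)+6)}\omega_F(\delta).
\end{equation*}
Comparing $F$ with the constant $F(\zeta)$, we obtain \eqref{eqlocdist}.

By Theorem~\ref{thmdist}, there is $f_\delta\in\Ok(Z\cap D)$ with $|F-f_\delta|\le C\omega_F(\delta)e^{N\psi}$. For $s\le0$, we have $\chi'(s)\ge1/(\delta+|s|)$, so $e^{\chi(s)}\le\delta/(\delta+|s|)$, which gives \eqref{eqinside}. Finally, \eqref{eqoutside} follows from $\chi(1/2)\le3/\delta$.
\end{proof}

\begin{cor}\label{corjackson}
{\rm(i)} Every bounded holomorphic function $f$ on $Z\cap\{\rho<0\}$ is a locally uniform limit of functions in $\Ok(Z\cap D)$ which are bounded by $C\sup|f|$ on $K$.

{\rm(ii)} Let $Z$ be an analytic subvariety of a neighbourhood of $\overline\B$, and let $\rho$ be a large multiple of $|z|^2-1$. There is $C$ such that for $F$ as in Theorem~\ref{thmrate} and $k\ge C$, there is a polynomial $p_k$ of degree at most $k$ with
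\begin{equation*}
\|F-p_k\|_{Z\cap\overline\B}\le C\bigl(\omega_F(C/k)+e^{-k/C}\|F\|_D\bigr).
\end{equation*}
In particular, every continuous function on $Z\cap\overline\B$ which is holomorphic on $Z\cap\B$ is a uniform limit of polynomials.
\end{cor}

If $\omega_F(\delta)=O(\delta^\alpha)$, then the error in (ii) is $O(k^{-\alpha})$. For the unit disc, this is the rate in Jackson's theorem.

\begin{proof}
For (i), we extend $f$ by $0$ to $D$ and use \eqref{eqinside}. For (ii), write $\{\rho<1/2\}=\B(0,R_1)$, and fix $1<R<R_1$. By Cartan's Theorem~B, the open mapping theorem and \eqref{eqoutside}, $f_\delta$ has a holomorphic extension to $\B(0,R)$ which is bounded by $Ce^{C/\delta}\|F\|_D$. Its Taylor polynomial of degree $k$ approximates it on $\overline\B$ within $Ce^{C/\delta}R^{-k}\|F\|_D$. It remains to take $\delta$ equal to a large constant times $1/k$.
\end{proof}

\section{The distance to the holomorphic functions}\label{sectdist}

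We fix $Z$ and $Q$ as in Theorem~\ref{thmdist}. Let $T$ be the set of all invertible complex affine maps $t:\Cn\to\Cn$ such that $t(\B)\subseteq Q$, and let
\begin{equation*}
V_t:=\B\cap t^{-1}(Z).
\end{equation*}
We will derive Theorem~\ref{thmdist} from the following local estimate, in which an exponential loss is allowed. What matters is that the rate $\eta$ of this loss can be made small without changing the radius $r$.

\begin{prop}\label{proplocal}
There is $r\in(0,1/2)$ such that for each $\eta\in(0,1/2)$, there is $C_\eta\ge1$ with the following property. Let $t\in T$, let $N\ge1$, and let $\phi$ be a plurisubharmonic function on $\B$ with Lipschitz constant at most $8$. If $F$ is a function on $V_t$ such that
\begin{equation}\label{eqlochyp}
\dist_{N\phi}\bigl(F,V_t\cap\B(z,\eta)\bigr)\le1\quad\text{for }|z|\le r,
\end{equation}
then $\dist_{N\phi}(F,V_t\cap\B(0,r))\le C_\eta e^{N\eta}$.
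\end{prop}

The passage from this estimate to a global one is a variant of Grauert's bumping method, \cite{Gra}, where we bump the weight instead of the domain.

\begin{proof}[Proof of Theorem~\ref{thmdist}]
By \eqref{eqslow}, if $B(\zeta,1)$ meets $B(\zeta',1)$, then $|\cdot|_\zeta$ and $|\cdot|_{\zeta'}$ differ by at most a factor $4$. Hence, for $s,s'\le1$,
\begin{equation}\label{eqengulf}
B(\zeta,s)\cap B(\zeta',s')\neq\emptyset\quad\Longrightarrow\quad B(\zeta,s)\subseteq B(\zeta',s'+8s).
\end{equation}
Take a maximal family of disjoint ellipsoids $B(\zeta_j,r/72)$. By \eqref{eqengulf}, the $B(\zeta_j,r/8)$ cover $D$. Comparing volumes, we see that each $B(\zeta_j,1)$ meets fewer than $m$ other $B(\zeta_i,1)$, where $m$ depends only on $n$ and $r$. We can thus divide the indices into classes $J_1,\dots,J_m$, such that the $B(\zeta_j,1)$ in each class are disjoint.

Choose $t_j\in T$ with $t_j(\B)=B(\zeta_j,1)$. Let $\beta\ge0$ be a smooth function with compact support in $\B(0,r/4)$ which equals $1$ on $\B(0,r/8)$, and let
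\begin{equation*}
\psi_l:=\psi-\epsilon\sum_{j\in J_1\cup\dots\cup J_l}\beta\circ t_j^{-1},\qquad l=0,\dots,m.
\end{equation*}
By \eqref{eqslow} and \eqref{eqweight}, we can fix $\epsilon>0$, depending only on $n$, $r$ and $c_0$, such that each $\psi_l$ is plurisubharmonic and $|d^2\psi_l(z)(v,v)|\le2|v|_z^2$. Note that $\psi_l\le\psi_0=\psi$ and $\psi_m\le\psi-\epsilon$. We let $\eta:=\min(r/64,\epsilon/(2m))$, and choose $N$ so large that $\Gamma:=2C_\eta e^{N\eta}$ satisfies
\begin{equation}\label{eqgain}
\Gamma^me^{-N\epsilon}\le1/2.
\end{equation}
For a function $F$ on $Z\cap D$, we write
\begin{equation*}
[F]_l:=\sup_{\zeta\in D}\dist_{N\psi_l}\bigl(F,Z\cap B(\zeta,2\eta)\bigr).
\end{equation*}

We claim that if $[F]_{l-1}\le a$, where $a>0$, then there is a function $F'$ such that
\begin{equation}\label{eqstep}
[F']_l\le\Gamma a\quad\text{and}\quad|F'-F|\le\Gamma ae^{N\psi}.
\end{equation}
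Let $j\in J_l$. The Hessian of $\psi_{l-1}\circ t_j$ has norm at most $8$ on $\B$. Subtracting the first order Taylor polynomial at $0$, we get $\psi_{l-1}\circ t_j=\operatorname{Re}\ell+\phi$, where $\ell$ is complex affine and $\phi$ is as in Proposition~\ref{proplocal}. Since $t_j(\B(z,\eta))\subseteq B(t_j(z),2\eta)$, the function $a^{-1}e^{-N\ell}F\circ t_j$ satisfies \eqref{eqlochyp}. There is thus a holomorphic function $h_j$ such that
\begin{equation*}
|F-h_j|\le\Gamma ae^{N\psi_{l-1}}\quad\text{on }Z\cap B(\zeta_j,r).
\end{equation*}
We let $F'=h_j$ on $Z\cap B(\zeta_j,r/2)$ for $j\in J_l$, and $F'=F$ elsewhere. The second inequality in \eqref{eqstep} is then clear. For the first one, consider $B=B(\zeta,2\eta)$. If $B$ meets $B(\zeta_j,r/4)$ for some $j\in J_l$, then $B\subseteq B(\zeta_j,r/2)$ by \eqref{eqengulf}, so $F'$ is holomorphic on $Z\cap B$. Otherwise, $\psi_l=\psi_{l-1}$ on $B$, and there are two possibilities. If $B$ meets $B(\zeta_j,r/2)$ for some $j\in J_l$, then $B\subseteq B(\zeta_j,r)$, and $|F'-h_j|\le|F-h_j|$ on $Z\cap B$. If not, then $F'=F$ on $Z\cap B$. This proves the claim.

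Assume now that $[F]_0\le a$. Applying the claim for $l=1,\dots,m$, and using \eqref{eqgain}, we get a function $F_1$ such that
\begin{equation*}
[F_1]_0\le e^{-N\epsilon}[F_1]_m\le a/2\quad\text{and}\quad|F_1-F|\le m\Gamma^mae^{N\psi}.
\end{equation*}
We repeat this with $F_1$ and $a/2$, and so on. The resulting sequence converges in the weighted supremum norm to a function $h$ with $[h]_0=0$ and $|F-h|\le2m\Gamma^mae^{N\psi}$. Locally, $h$ is a uniform limit of holomorphic functions, so it is holomorphic. Since $2\eta\le1$, the theorem follows.
\end{proof}

To prove Proposition~\ref{proplocal}, we need the general version of the resolution \eqref{eqcusp}.

\begin{df}
A uniformly bounded family $(g_t)_{t\in S}$ of holomorphic matrices on an open set $U$ has \emph{uniform division} if the following holds. For each $z\in U$ and each neighbourhood $U_1\subseteq U$ of $z$, there are a neighbourhood $U_2\subseteq U_1$ of $z$ and a constant $C$, both independent of $t$, such that every bounded section $f$ of the sheaf $\im g_t$ over $U_1$ can be written on $U_2$ as $f=g_ta$, where $a$ is holomorphic and $\|a\|_{U_2}\le C\|f\|_{U_1}$.

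We use the same term for morphisms $\Ok^p\to\Ok_{V_t}$, where sections of $\Ok_{V_t}$ are measured by their supremum on $V_t$.
\end{df}

\begin{prop}\label{propres}
Assume that $Z$ has pure dimension. There are a ball $U\subseteq\B$ centered at $0$ and a partition of $T$ into finitely many sets $S$, such that for $t\in S$, there is an exact sequence
\begin{equation}\label{eqres}
\Ok^{p_{2n}}\xrightarrow{\varphi_{2n,t}}\cdots\xrightarrow{\varphi_{2,t}}\Ok^{p_1}\xrightarrow{\varphi_{1,t}}\Ok^{p_0}\xrightarrow{\varphi_{0,t}}\Ok_{V_t}\to0
\end{equation}
on $U$, where the ranks depend only on $S$, and each family $(\varphi_{k,t})_{t\in S}$ has uniform division on $U$.
\end{prop}

This is proved in Section~\ref{sectres}. Given it, Proposition~\ref{proplocal} is a matter of cohomology with bounds, in the spirit of \cite{Hor}, Section~7.6.

\begin{proof}[Proof of Proposition~\ref{proplocal}]
We first reduce to the case of pure dimension. Let $Z_d$ be the union of the irreducible components of $Z$ of dimension $d$, and view $\C^{n-d}$ as a coordinate subspace of $\Cn$. Then $Z'=\bigcup_dZ_d\times\C^{n-d}\subseteq\Omega\times\Cn$ has pure dimension $n$, it projects to $Z$, and it contains $Z\times\{0\}$. We replace $Q$ by $Q\times\overline\B$ and $t$ by $t\times\mathrm{id}$, and pull back $F$ and $\phi$ by the projection. This preserves \eqref{eqlochyp}, and the conclusion for $Z$ follows from the one for $Z'$ by restriction.

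We can thus take $U$ from Proposition~\ref{propres}. Choose $r<1/2$ such that $E:=\overline{\B(0,r)}\subseteq U$, and fix $\eta$ and one of the sets $S$. We will treat all data at once, so we let $i=(t_i,N_i,\phi_i,F_i)$ run through all quadruples which satisfy the hypotheses and have $t_i\in S$. We call a family $(u_i)$ of functions \emph{admissible} if locally,
\begin{equation}\label{eqadm}
|u_i|\le Ce^{N_i(\phi_i+\eta')}
\end{equation}
for some $C$ and $\eta'<\eta$, where the neighbourhood, $C$ and $\eta'$ do not depend on $i$. Let $\mathcal A$ be the sheaf on $U$ of admissible families of holomorphic functions. Let $\mathcal G$ be the sheaf on $U$ of admissible families where $u_i$ is an arbitrary function on $V_{t_i}$, and let $\mathcal F\subseteq\mathcal G$ be the subsheaf where all $u_i$ are holomorphic.

The sequences \eqref{eqres} induce a complex
\begin{equation}\label{eqAres}
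\mathcal A^{p_{2n}}\to\cdots\to\mathcal A^{p_0}\to\mathcal F\to0,
\end{equation}
and this complex is exact. Indeed, let a family in the kernel of one of the maps satisfy \eqref{eqadm} on a neighbourhood $U_1$ of a given point. By uniform division, it has a preimage on $U_2$ which satisfies \eqref{eqadm} with $\eta'+8\operatorname{diam}U_1$ in place of $\eta'$, and this number is less than $\eta$ if $U_1$ is small.

We claim that $H^q(E,\mathcal A)=0$ for $q\ge1$. Let $\mathcal E^q$ be the sheaf of families of $(0,q)$-forms such that locally,
\begin{equation*}
\int\bigl(|u_i|^2+|\dbar u_i|^2\bigr)e^{-2N_i(\phi_i+\eta')}\le C
\end{equation*}
for some $C$ and $\eta'<\eta$ independent of $i$. These sheaves are fine. The kernel of $\dbar$ on $\mathcal E^0$ is $\mathcal A$, by the mean value inequality on small balls and the Lipschitz bound on $\phi_i$. A section of $\mathcal E^q$ over a closed ball, or a point, satisfies such an estimate on a slightly larger open ball, with a single choice of $C$ and $\eta'$. By \eqref{eqhor}, it is therefore $\dbar$-exact if it is $\dbar$-closed and $q\ge1$. Thus $\mathcal E^\bullet$ is a fine resolution of $\mathcal A$, and the claim follows.

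Let $\mathcal K$ be the image of the first map in \eqref{eqAres}. Splitting \eqref{eqAres} into short exact sequences, we get that
\begin{equation*}
H^1(E,\mathcal F)\cong H^{2n+1}(E,\mathcal K)=0,
\end{equation*}
since $E$ is a compact space of topological dimension $2n$.

By \eqref{eqlochyp}, for each $z\in E$, there are holomorphic functions $h_{i,z}$ such that $|F_i-h_{i,z}|\le2e^{N_i\phi_i}$ on $V_{t_i}\cap\B(z,\eta)$. The admissible families $(F_i-h_{i,z})_i$ define a section of $\mathcal G/\mathcal F$ over $E$. Since $H^1(E,\mathcal F)=0$, it lifts to a section $(u_i)$ of $\mathcal G$ over $E$. Then $F_i-u_i$ is holomorphic on $V_{t_i}\cap\B(0,r)$, and by compactness, $|u_i|\le Ce^{N_i(\phi_i+\eta)}$ there, with $C$ independent of $i$. As there are only finitely many sets $S$, this proves the proposition.
\end{proof}

\section{Uniform free resolutions on varieties of pure dimension}\label{sectres}

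In this section we prove Proposition~\ref{propres}. Let us call $S\subseteq T$ \emph{good} if sequences \eqref{eqres} with uniform division exist for $t\in S$ on some neighbourhood of $0$. It is enough to show that every ultrafilter on $T$ contains a good set. Indeed, if $T$ were not a finite union of good sets, then their complements would have the finite intersection property, and would thus all belong to one ultrafilter.

We therefore fix an ultrafilter $\U$ on $T$. Limits are taken along $\U$, so every bounded family of numbers has a limit. Statements about families indexed by $t$ are understood to hold for all $t$ in some set in $\U$, and \emph{near $0$} means on a neighbourhood of $0$ which does not depend on $t$. A \emph{scalar} is a family $\lambda=(\lambda_t)$ of complex numbers. With these conventions, the scalars form a field.

\subsection{Tame families}

\begin{df}
A family $u=(u_t)$ of holomorphic functions near $0\in\Cn$ is \emph{tame} if $u_t(z)=G(z,\tau_t)$, where $G$ is a convergent power series in $z$ and finitely many parameters $\tau$, and $\tau_t\to0$. We then write $u_\infty:=G(\cdot,0)$, which is the uniform limit of $u_t$ near $0$.
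\end{df}

The tame families form a ring $\T_n$, which contains $\Ok_n$ and the bounded scalars. We say that a submodule $M\subseteq\T_n^m$ is \emph{saturated} if it contains every tame vector which is a scalar multiple of an element of $M$. The results of this subsection are a substitute for the local flattening theorem in \cite{HLT}. The first lemma uses Noetherianity in the same way as Denef and van den Dries, \cite{DD}.

\begin{lma}\label{lmanorm}
Every non-zero $u\in\T_n^m$ can be written as $\lambda v$, where $\lambda\neq0$ is a bounded scalar, $v\in\T_n^m$ and $v_\infty\neq0$. In particular, a scalar multiple of $u$ which is uniformly bounded near $0$ is tame.
\end{lma}

\begin{proof}
Let $G$ represent $u$, and expand its components in powers of $z$. The coefficients generate an ideal in $\C\{\tau\}$, which is generated by finitely many of them, say $c_1,\dots,c_l$. By Krull's intersection theorem, $G=\sum c_iG_i$ for some $G_i\in\C\{z,\tau\}^m$. Let $\lambda_t=\max_i|c_i(\tau_t)|$, which is non-zero since $u\neq0$. Then
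\begin{equation*}
v_t:=u_t/\lambda_t=\sum\bigl(c_i(\tau_t)/\lambda_t\bigr)G_i(\cdot,\tau_t)
\end{equation*}
is tame. Among $l$ fixed Taylor coefficients of $v_t$, one has modulus $1$, so $v_\infty\neq0$. If $\mu u=\mu\lambda v$ is bounded near $0$, then the scalar $\mu\lambda$ is bounded, so $\mu u$ is tame.
\end{proof}

\begin{lma}\label{lmadiv}
Let $u,g_1,\dots,g_p\in\T_n^m$, where all $g_{j,\infty}\neq0$. There are $a_j\in\T_n$ such that $u-\sum a_jg_j$ is either zero, or of the form $\lambda v$ as in Lemma~\ref{lmanorm}, with $\ini(v_\infty)$ not divisible by any $\ini(g_{j,\infty})$.
\end{lma}

\begin{proof}
Represent $u$ and $g_j$ by series $G$ and $G_j$ with common parameters $\tau$. If we give $\tau$ sufficiently large weights in the linear form $L$, then $\ini(G_j)=\ini(g_{j,\infty})$. We divide $G$ by the $G_j$ using Theorem~\ref{thmdiv}, and substitute $\tau=\tau_t$. The remainder contains no monomial divisible by any $\ini(g_{j,\infty})$, and if it is non-zero, we apply Lemma~\ref{lmanorm} to it.
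\end{proof}

\begin{lma}\label{lmaquot}
Let $u,g\in\T_n$, $g\neq0$. If $u_t/g_t$ is holomorphic and uniformly bounded near $0$, then $u/g$ is tame.
\end{lma}

\begin{proof}
By Lemma~\ref{lmanorm}, we may assume that $g_\infty\neq0$. Divide $u$ by $g$ as in Lemma~\ref{lmadiv}, and assume that the remainder $\lambda v$ is non-zero. Then $v_t/g_t$ is holomorphic near $0$. In suitable linear coordinates, $g_\infty$ has no zeros on a set $\{|z'|\le\epsilon',|z_n|=\epsilon\}$, where $\epsilon$ and $\epsilon'$ are small. By the maximum principle, $v_t/g_t$ converges uniformly near $0$. Hence $g_\infty$ divides $v_\infty$, so $\ini(g_\infty)$ divides $\ini(v_\infty)$, which is a contradiction.
\end{proof}

\begin{lma}\label{lmasat}
Let $M\subseteq\T_n^m$ be saturated.

{\rm(i)} $M$ is finitely generated.

{\rm(ii)} If $g:\T_n^p\to\T_n^m$ is a tame matrix with image $M$, then $\ker g$ is saturated, and hence the image of a tame matrix $c$. There are $S\in\U$ and a neighbourhood $U$ of $0$, such that $(g_t,c_t)$ is exact on $U$ for all $t\in S$, and $(g_t)_{t\in S}$ has uniform division on $U$.
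\end{lma}

\begin{proof}
By Dickson's lemma, there are finitely many $g_j\in M$ with $g_{j,\infty}\neq0$, such that $\ini(v_\infty)$ is divisible by some $\ini(g_{j,\infty})$ whenever $v\in M$ and $v_\infty\neq0$. If we divide $u\in M$ by the $g_j$, then a non-zero remainder $\lambda v$ in Lemma~\ref{lmadiv} would have $v\in M$, which is impossible. This proves (i).

In (ii), it is clear that $\ker g$ is saturated. We show first that $(g_\infty,c_\infty)$ is exact at $0$. Assume that $b\in\Ok_n^p$ and $g_\infty b=0$. Then $gb\to0$, so by Lemma~\ref{lmanorm} and saturation, $gb=\lambda ga$ for some $a\in\T_n^p$ and some scalar $\lambda\to0$. Hence $b-\lambda a\in\im c$, and passing to the limit, $b\in\im c_\infty$.

Let $U_0$ be a ball centered at $0$ on which $g_t$ and $c_t$ are bounded and converge uniformly. Take $\Delta\subseteq U_0$ and $\epsilon$ from Lemma~\ref{lmapriv} for the pair $(g_\infty,c_\infty)$ at $0$, and let $U$ be the interior of $\Delta$. Let $\mathcal P$ be the set of all pairs $(g',c')$ of holomorphic matrices on $U_0$ such that $g'c'=0$, $\|g'-g_\infty\|_{U_0}\le\epsilon$ and $\|c'-c_\infty\|_{U_0}\le\epsilon$. Then $S:=\{t:(g_t,c_t)\in\mathcal P\}$ belongs to $\U$. For $(g',c')\in\mathcal P$, the sheaf $\ker g'$ is generated by its sections over $U_0$, by Cartan's Theorem~A, and these lie in $\im c'$ on $U$ by Lemma~\ref{lmapriv}. Thus every pair in $\mathcal P$ is exact on $U$.

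Now let $U_1\subseteq U$ be a ball centered at a point $z$. We apply Lemma~\ref{lmapriv} at $z$ to each pair in $\mathcal P$, with a privileged neighbourhood $\Delta'\subseteq U_1$. The estimate that we get is valid for all nearby pairs in $\mathcal P$. Since $\mathcal P$ is compact by Montel's theorem, finitely many sets $\Delta'$ and one constant $C$ suffice for all of $\mathcal P$. Let $U_2$ be the interior of the intersection of these sets. If $t\in S$, then by Cartan's Theorem~B, a section $f$ of $\im g_t$ over $U_1$ equals $g_tb$ for some $b\in\Ok(U_1)^p$. Hence $f=g_t(b-c_ta)$ on $U_2$, with $a$ chosen such that $\|b-c_ta\|_{U_2}\le C\|f\|_{U_1}$.
\end{proof}

\subsection{Construction of the resolution}

It remains to find generators like $1$ and $w$ in Section~\ref{ssectcusp}. As in that example, we do this by means of traces. This step is an analogue of the reduced fibre theorem in rigid geometry, cf.\ \cite{BLR}.

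\begin{proof}[Proof of Proposition~\ref{propres}]
Let $d=\dim Z$. We have to find a good set in $\U$.

\emph{Step 1: A common finite projection.} The set $T$ is bounded in the space of affine maps, so $t$ tends to an affine map $t_\infty$, which need not be invertible. Let $h_1,\dots,h_l$ generate the ideal sheaf of $Z$ near $t_\infty(0)\in Q$. The families $h_j\circ t$ are tame, with parameters $t-t_\infty$, and they generate the ideal sheaf of $V_t$ near $0$. They belong to the saturated ideal $I\subseteq\T_n$ of all tame families which vanish on $V_t$ near $0$. Let $I_\infty:=\{u_\infty:u\in I\}$. If $I_\infty=\Ok_n$, then $V_t$ is empty near $0$, and we take all $p_k=0$.

Otherwise, we choose linear coordinates $z=(x,y)\in\C^{d'}\times\C^{n-d'}$ such that $\Ok_{d'}\to\Ok_n/I_\infty$ is finite and injective. By Lemma~\ref{lmanorm}, $I\cap\T_{d'}=0$. Take a finite set of generators of $I$ which includes the $h_j\circ t$, represent them by series in $\C\{x,y,\tau\}$, and let $W$ be the germ of a complex space defined by these series. The projection $\Pi$ of $W$ to the $(x,\tau)$-space is finite. Hence the ideal of $W$ contains, for each $j$, a Weierstrass polynomial $P_j(x,\tau;y_j)$ in $y_j$, of degree $\nu_j$, say. We represent $W$ in a small polydisc, such that all roots of the $P_j$ stay in its $y$-factor $U''$. The fibre of $W$ over $\tau=\tau_t$ is the part of $V_t$ in a polydisc $U'\times U''$, with its reduced structure. From now on, $V_t$ denotes this part, and $\pi:V_t\to U'$ denotes the finite projection. We will shrink $U'$ finitely many times. Because of the $P_j$, this makes $V_t$ lie in any given neighbourhood of $0$.

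The image of $\Pi$ is an analytic set. Its defining functions give elements of $I\cap\T_{d'}=0$, so they vanish identically for $\tau=\tau_t$. Thus $\pi$ is surjective, and $d'=d$. Since $V_t$ has pure dimension, $\pi$ is a branched covering. Its number of sheets $k$ is at most $\prod\nu_j$, so we may assume that $k$ is independent of $t$. If $f$ is holomorphic on $V_t$, then summation over generic fibres defines a holomorphic function $\Tr f$ on $U'$. By Newton's identities, we have over any open subset of $U'$ that
\begin{equation}\label{eqnewton}
\|\Tr f\|\le k\|f\|\quad\text{and}\quad\|f\|\le C\max_{1\le j\le k}\|\Tr f^j\|^{1/j},
\end{equation}
where $C$ depends only on $k$.

\emph{Step 2: If $u\in\T_n$, then $\Tr u\in\T_d$.} By adding parameters, we may assume that $u$ is represented by a series in $\C\{x,y,\tau\}$. The coherent sheaf $\Pi_*\Ok_W$ is the cokernel of a matrix $H(x,\tau)$, and multiplication by this series is induced by a square matrix $A(x,\tau)$ which preserves $\im H$. Finite direct images commute with restriction to $\tau=\tau_t$. For generic $x$, the cokernel of $H_t(x)$ is therefore the space of functions on $\pi^{-1}(x)$, and $\Tr u_t(x)$ is the trace of $A_t(x)$ on this cokernel. Let $H'$ be a square submatrix of $H$ of maximal size such that $\det H'\neq0$ in $\T_d$, and let $(AH)'$ be the corresponding submatrix of $AH$. The columns of $H_t(x)$ which meet $H'$ generically form a basis of its image, so
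\begin{equation*}
\Tr u=\tr A-\tr\bigl((H')^{-1}(AH)'\bigr),
\end{equation*}
where the last term is absent if $H_t=0$. By Cramer's rule, $\Tr u$ is a quotient of tame families. It is holomorphic and bounded near $0$, and hence tame by Lemma~\ref{lmaquot}.

\emph{Step 3: The generators.} Let $R$ be the $\T_n$-algebra of all families $\mu_tu_t|_{V_t}$ which are uniformly bounded on $V_t$ near $0$, where $u\in\T_n$ and $\mu$ is an arbitrary scalar. Two such families are identified if they agree on $V_t$ near $0$. By Step~2 and Lemma~\ref{lmanorm}, $\Tr$ maps $R$ to $\T_d$. For $u,v\in R$, we let
\begin{equation*}
\langle u,v\rangle:=(\Tr uv)_\infty\in\Ok_d.
\end{equation*}

We claim that every non-zero $u\in R$ can be written as $\lambda u'$, where $\lambda$ is a scalar, $u'\in R$, and $\langle u',v\rangle\neq0$ for some $v\in R$. By \eqref{eqnewton}, not all of $\Tr u,\dots,\Tr u^k$ vanish. We write those that do not as $\Tr u^j=\lambda_js_j$ by Lemma~\ref{lmanorm}, and let $\lambda=\max|\lambda_j|^{1/j}$. Then $u'=u/\lambda$ is bounded by \eqref{eqnewton}, and $\langle u',(u')^{j-1}\rangle\neq0$ for an index $j$ which attains the maximum. This proves the claim.

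A matrix of the form $(\Tr u_iv_j)$ has rank at most $k$ at every point. We can thus choose $u_1,\dots,u_m,v_1,\dots,v_m\in R$ such that $\det(\langle u_i,v_j\rangle)\neq0$ and $m$ is maximal. For $f$ holomorphic on $V_t$, let
\begin{equation*}
\Lambda_tf:=\bigl(\Tr(fv_{1,t}),\dots,\Tr(fv_{m,t})\bigr).
\end{equation*}
This defines a $\T_d$-linear map $\Lambda:R\to\T_d^m$. If $u=\lambda u'$ and $v$ are as in the claim, then $(\Lambda u')_\infty\neq0$, since otherwise we could increase $m$ by adding $u'$ and $v$ to the lists. Thus $\Lambda$ is injective. Moreover, if $\mu\Lambda u=\mu\lambda\Lambda u'$ is tame, then $\mu\lambda$ is bounded, so $\mu u\in R$. Thus $\Lambda(R)$ is saturated.

By Lemma~\ref{lmasat}(i), $R$ is generated over $\T_d$ by the entries of a finite row $w=(w_1,\dots,w_p)$. We include among these all monomials $y^\beta$ with $\beta_j<\nu_j$, and we take $w_1=1$. By Weierstrass division by the $P_j$, the morphism $w_t:\Ok_{U'}^p\to\pi_*\Ok_{V_t}$ is then surjective.

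\emph{Step 4: Uniform division by $w$.} Let $g$ be the matrix with columns $\Lambda w_i$. Its image is $\Lambda(R)$, so we can take $c$ and $S$ as in Lemma~\ref{lmasat}(ii). Since $\Lambda(wc)=gc=0$, we have $wc=0$ in $R$. After shrinking $U'$ and $S$, we get for all $t\in S$ that $w_t$ and the $v_{j,t}$ are uniformly bounded on $V_t$, that $g_t=\Lambda_tw_t$, and that
\begin{equation*}
\ker g_t=\im c_t\subseteq\ker w_t\quad\text{on }U'.
\end{equation*}
Hence $\Lambda_t$ is an isomorphism of sheaves from $\pi_*\Ok_{V_t}$ onto $\im g_t$, and it is uniformly bounded. Let $U_1'\subseteq U'$ be a neighbourhood of a point $x_0$, and let $f$ be bounded and holomorphic on $\pi^{-1}(U_1')$. Dividing $\Lambda_tf$ by $g_t$, we get a holomorphic vector $a=a(x)$ such that
\begin{equation}\label{eqbase}
f=w_ta\ \text{ on }\pi^{-1}(U_2'),\qquad\|a\|_{U_2'}\le C\|f\|_{\pi^{-1}(U_1')},
\end{equation}
where the neighbourhood $U_2'$ of $x_0$ and $C$ do not depend on $t\in S$ or $f$.

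We now let $\varphi_{0,t}:\Ok^p\to\Ok_{V_t}$ be the morphism on $U'\times U''$ given by $w_t$, and check that it has uniform division. Let $U_1$ be a polydisc of radius $\epsilon$ centered at $(x_0,y_0)$. For each $t$ and $j$, there is $\epsilon_j\in(\epsilon/2,\epsilon)$ such that the circle $|y_j-y_{0,j}|=\epsilon_j$ has distance at least $\epsilon/(8\nu_j)$ to the roots of $P_j(x_0,\tau_t;\cdot)$. Then $|P_j(x_0,\tau_t;\cdot)|$ has a positive lower bound on this circle, independent of $t$. There is thus a neighbourhood $U_1'$ of $x_0$, independent of $t$, such that $P_j(x,\tau_t;\cdot)$ has no zeros on the circle when $x\in U_1'$. The part of $\pi^{-1}(U_1')$ where $|y_j-y_{0,j}|<\epsilon_j$ for all $j$ is then both open and closed, and it is contained in $U_1$ if $U_1'$ is small. Given a bounded holomorphic function on $V_t\cap U_1$, we restrict it to this part, extend it by $0$ to $\pi^{-1}(U_1')$, and apply \eqref{eqbase}. This gives the required estimate on $U_2=U_2'\times\{\max_j|y_j-y_{0,j}|<\epsilon/2\}$.

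\emph{Step 5: The syzygies.} The module $M=\{a\in\T_n^p:wa=0\text{ in }R\}$ is saturated. By Lemma~\ref{lmasat}, there are tame matrices $\varphi_1,\dots,\varphi_{2n}$ with $\im\varphi_1=M$ and $\im\varphi_{j+1}=\ker\varphi_j$. By the same lemma, after shrinking $S$, all of them have uniform division on some neighbourhood $U$ of $0$, and \eqref{eqres} is a complex on $U$ which is exact except possibly at $\Ok^{p_0}=\Ok^p$.

To see that it is exact there as well, write $w_i=b_i/\lambda_i$, where $b_i\in\T_n$ and $\lambda_i\neq0$ is a bounded scalar. Since $w_1=1$, the sheaf $\ker\varphi_{0,t}$ is generated near $0$ by the vectors
\begin{equation*}
(h_j\circ t)e_1\quad\text{and}\quad\lambda_{i,t}e_i-b_{i,t}e_1.
\end{equation*}
These are finitely many elements of $M=\im\varphi_1$. After a last shrinking of $U$ and $S$, they are sections of $\im\varphi_{1,t}$ over $U$ for all $t\in S$. Hence $S$ is good.
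\end{proof}

\section{Approximation on arbitrary complex spaces}\label{sectspaces}

We now reduce Theorem~\ref{thmmain} to the setting of Section~\ref{sectapprox}.

\begin{proof}[Proof of Theorem~\ref{thmmain}]
After replacing $X$ by a suitable relatively compact neighbourhood of $K$, and $\rho$ by a multiple of it, we may assume that $\rho:X\to(-\infty,3)$ is proper, and strictly plurisubharmonic of class $C^2$ where $\rho>-4$. Then $X$ has an exhaustion which is strictly plurisubharmonic outside a compact set. By Narasimhan's solution of the Levi problem, \cite{Na2}, there is a proper holomorphic surjection $\pi:X\to X'$ onto a Stein space, such that $\pi_*\Ok_X=\Ok_{X'}$ and $\pi$ is biholomorphic outside finitely many connected fibres of positive dimension. By the maximum principle, these fibres lie in $\{\rho\le-4\}$. The function to be approximated thus descends to $\pi(K)$.

Let $\gamma$ be a smooth convex function which is constant for $s\le-3$, has $\gamma'(s)>0$ for $s>-3$, and equals $s$ for $s\ge-1$. Let $\theta$ be smooth, equal to $1$ for $s\le-2$ and to $0$ for $s\ge-1$, and let $u$ be a smooth strictly plurisubharmonic function on $X'$. For small $\epsilon>0$, $\gamma(\rho)+\epsilon\theta(\rho)u$ is a strictly plurisubharmonic $C^2$ function on $X'$. It equals $\rho$ where $\rho\ge-1$, and it is negative elsewhere. Since $X'$ has bounded embedding dimension, it can be embedded as a closed subvariety $Z$ of some $\Cn$, \cite{Na1}. We may thus assume that $X=Z$, and that $\rho$ is strictly plurisubharmonic everywhere.

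Next, we extend $\rho$ by Richberg's gluing method, \cite{Ric}. Cover the compact set $K'=\{\rho\le2\}$ by finitely many balls $U_i'\Subset U_i\subseteq\Cn$, such that $\rho$ has a strictly plurisubharmonic $C^2$ extension $\rho_i$ to a neighbourhood of $\overline U_i$. Take $\theta_i\in C_0^\infty(U_i)$ equal to $3$ on $U_i'$, and let
\begin{equation*}
\tilde\rho:=\epsilon\,\widetilde\max(\rho_i/\epsilon+\theta_i)-\epsilon\,\widetilde\max(\theta_i),
\end{equation*}
where at each point $z$, we use the indices $i$ such that $z\in U_i$. Near a point of $K'\cap\partial U_i$, the index $i$ can be omitted in both terms. Hence $\tilde\rho$ is of class $C^2$ near $K'$, and it equals $\rho$ on $Z$. Its Levi form is bounded from below by a convex combination of the Levi forms of the $\rho_i$, up to an error $O(\epsilon)$. For small $\epsilon$, it is therefore strictly plurisubharmonic near the closure of a bounded open set $\Omega\supseteq K'$.

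Let $h$ be a tuple of entire functions whose zero set in $\overline\Omega$ is $Z\cap\overline\Omega$. Since $\rho>2$ on $Z\cap\partial\Omega$, we have $\tilde\rho+C|h|^2>1$ on $\partial\Omega$ for large $C$. This function satisfies the assumptions of Section~\ref{sectapprox}, and the theorem follows from \eqref{eqinside}.
\end{proof}

\begin{cor}\label{cormaps}
In Theorem~\ref{thmmain}, assume that $\rho$ is strictly plurisubharmonic of class $C^2$ on $X$, and let $Y$ be a complex manifold. Then every continuous map $f:K\to Y$ which is holomorphic in $\{\rho<0\}$ is a uniform limit of holomorphic maps from neighbourhoods of $K$ to $Y$.
\end{cor}

\begin{proof}
We argue as Forstneri\v{c} in \cite{Fo}, Section~2. The tool is Poletsky's theorem, \cite{Pol}, Theorem~3.1: if a compact set $K\subseteq\Cn$ has a basis of Stein neighbourhoods, and $f:K\to Y$ is locally on $K$ a uniform limit of holomorphic maps, then the graph of $f$ has a basis of Stein neighbourhoods in $\Cn\times Y$.

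In the proof of Theorem~\ref{thmmain}, $\pi$ is now an isomorphism, so we may assume that we are in the setting of Section~\ref{sectapprox}. The sets $\{\rho<\epsilon,|h|<\epsilon\}$ form a basis of Stein neighbourhoods of $K$ in $\Cn$. In particular, functions holomorphic near $K$ in $Z$ extend to neighbourhoods of $K$ in $\Cn$. For $\zeta\in K$, the strictly plurisubharmonic function
\begin{equation*}
\rho'(z):=\widetilde\max\bigl(\rho(z),\rho(\zeta)-3+C|z-\zeta|^2\bigr)\ge\rho(z)
\end{equation*}
equals $\rho$ near $\zeta$. Thus $Z\cap\{\rho'\le0\}$ is a neighbourhood of $\zeta$ in $K$, and for large $C$, it is mapped by $f$ into a coordinate chart. Theorem~\ref{thmmain} applied to $\rho'$ shows that $f$ satisfies the hypothesis of Poletsky's theorem.

We embed a Stein neighbourhood of the graph as a closed submanifold of some $\C^m$, and apply Theorem~\ref{thmmain} to the components of the resulting map $K\to\C^m$. Composing the approximants with a holomorphic retraction from a neighbourhood onto this submanifold, and then with the projection to $Y$, we get the required maps.
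\end{proof}

\section{Extension and translation on singular varieties}\label{sectnaive}

There are two shorter routes to approximation on a submanifold. One can extend the function to the ambient domain, or one can push it across the boundary along local holomorphic vector fields and then patch the pieces. The examples below show that neither is available on a singular subvariety of the ball.

\begin{ex}
Let $Z=\{y=0\}\cup\{y=(1-x)^2\}\subseteq\C^2$. The two components meet only at the point $(1,0)\in\partial\B$. Let $f=0$ on the first component and $f=1-x$ on the second. Then $f$ is continuous on $Z\cap\overline\B$ and holomorphic on $Z\cap\B$. If $\tilde f$ were a bounded holomorphic extension of $f$ to $\B$, then by the Schwarz lemma,
\begin{equation*}
|\tilde f(x,y)|\le\|\tilde f\|_\B\,|y|\,(1-|x|^2)^{-1/2}.
\end{equation*}
Taking $0<x<1$ and $y=(1-x)^2$, we would get $1-x\le\|\tilde f\|_\B(1-x)^{3/2}$, which fails as $x\to1$. By Montel's theorem, it follows that polynomials which converge to $f$ on $Z\cap\overline\B$, as in Corollary~\ref{corjackson}, cannot stay bounded on $\B$.
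\end{ex}

\begin{ex}
Let $Z=\{xy(x+y)(x+(3+z)y)=0\}\subseteq\C^3$ be Whitney's family of four lines. Near $\overline\B$, its singular set is the $z$-axis, which crosses the sphere. At each point of the axis near $\overline\B$, the tangent cone consists of four planes through the axis, whose cross-ratio is $3+z$ for a suitable ordering. The flow of a local holomorphic vector field tangent to $Z$ preserves the singular set and this cross-ratio, so it fixes the axis pointwise. Hence no such flow moves the boundary point $(0,0,1)$ into the ball.
\end{ex}

\end{document}
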